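\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\CO{\mathcal O}
\newcommand\CE{\mathcal E}
\newcommand\CF{\mathcal F}
\newcommand\CN{\mathcal N}
\newcommand\fL{\mathfrak L}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\rank{rk}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\val{val}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\pdeg{pdeg}

\title{Surfaces with many lines are rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth surface $X\subset\PP^3$ of degree~$d$ with more than
$\frac{55}8d^2+O(d^{5/3})$ lines cannot be deformed together with its lines,
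even to first order. Hence, up to the projective group, each degree has only
finitely many such surfaces. The bounds published since Clebsch (1861) all
have leading term~$11d^2$.
\end{abstract}

\maketitle

\section{Introduction}

We work over~$\C$. Throughout, $X=\{F=0\}\subset\PP^3$ is a smooth surface of
degree $d\ge3$.

\subsection{The principal results}
For $K3$-surfaces, the problem of counting curves of a given degree has an
answer in two parts: a sharp upper bound, and a threshold above which only
finitely many surfaces exist. A smooth quartic has at most $64$ lines
(B.~Segre~\cite{Segre}, S.~Rams and M.~Sch\"utt~\cite{RS64}), and finitely many
quartics have more than~$52$ (A.~Degtyarev, I.~Itenberg, and
A.~S.~Sert\"oz~\cite{DIS}). A smooth sextic $K3$-surface in~$\PP^4$ has at most
$285$ conics, and three of them have more than $260$
(Degtyarev~\cite{Degtyarev}). Both finiteness statements depend on the Torelli
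theorem.

For lines in surfaces of degree $d\ge5$, the state of affairs is very different,
as is pointed out in~\cite{Degtyarev}. The Fermat surface has $3d^2$ lines, and
better examples are known in a few degrees, see~\cite{BS,CHM,YZ}. In 1861,
A.~Clebsch~\cite{Clebsch} used G.~Salmon's flecnodal divisor to obtain the upper
bound $d(11d-24)$. It was lowered to $(d-2)(11d-6)$ by Segre~\cite{Segre}, to
$11d^2-30d+18$ by Th.~Bauer and Rams~\cite{BR}, and, for $d=5$, to $127$ by Rams
and Sch\"utt~\cite{RS5}. We know of no published bound with a smaller leading
coefficient, even for surfaces that move in a family. (The present record
for quintics, $85$ lines, is held by a pencil, see X.~Yu and Z.~Zhu~\cite{YZ}.)
Y.~Miyaoka's inequality bounds the number of \emph{disjoint} lines by $2d(d-2)$,
see~\cite{Miyaoka84}, but it does not bound the number of all lines, see
\cite[Remark~3]{Miyaoka09}.

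A first order deformation $F+\varepsilon G$ of~$X$ is \emph{trivial} if it is
induced by a vector field on~$\PP^3$. A line $M\subset X$ \emph{survives} the
deformation if it extends to a line in $\{F+\varepsilon G=0\}$ over
$\C[\varepsilon]/\varepsilon^2$. Our main result is a finiteness threshold
for all degrees.

\begin{theorem}[see \S\ref{proof.main}]\label{th.main}
There is an absolute constant~$C$ with the following property. If more than
\[
\tfrac{55}8d^2+Cd^{5/3}
\]
lines in~$X$ survive a first order deformation, then the deformation is
trivial. Consequently, for each~$d$, up to the projective group there are
finitely many smooth surfaces of degree~$d$ with more than this number of lines,
and each of them is defined over a number field.
\end{theorem}

A part of the argument applies to the rigid surfaces as well.

\begin{theorem}[see \S\ref{proof.all}]\label{th.all}
If $d$ is sufficiently large, every smooth surface of degree~$d$ has at most
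$\frac14\bigl(15+\sqrt{335}\bigr)d^2<8.326\,d^2$ lines.
\end{theorem}

We do not determine the true maximum, and we do not expect either coefficient to
be sharp. The constant~$C$ and the lower bound on~$d$ are not computed, so the
theorems say nothing new about small degrees.

The proofs compare the number~$N$ of lines with their average valency~$\bar v$,
which is roughly the number of lines that meet a given one (see \S\ref{s.config}).
We apply the Bogomolov inequality to two parabolic bundles on~$X$. The first one,
the symmetric square of the tangent bundle of~$\PP^3$, shows that many lines must
meet often:
\[
8N\le5d\,(5d-10+\bar v).
\]
The second one, a Higgs bundle of rank five built from the deformation, shows that
lines that move cannot meet often: $\bar v\le(6+o(1))d$. Both bundles are
restricted from~$\PP^3$, and the weights are small. A destabilizing subsheaf is
therefore given by polynomials of degree $o(d)$, and it can be analyzed by
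elementary means.

The use of fractional weights along curves goes back to
Miyaoka~\cite{Miyaoka08,Miyaoka09} and, for arrangements of lines in the plane,
to A.~Langer~\cite{Langer} and D.~Panov~\cite{Panov}. Our Higgs field is modelled
on C.~Simpson's~\cite{Simpson}. What is new here is the choice of the two bundles
and the study of their stability.

\subsection{Contents of the paper}
In \S\ref{S.small}, we count the lines that satisfy equations of low degree. The
Bogomolov inequality and its first application are in~\S\ref{S.Bogomolov}, and
deformations are treated in~\S\ref{S.deformations}. In \S\ref{S.valency}, which
is needed for Theorem~\ref{th.all} only, we extend Segre's bound on the valency
to all lines. The theorems are deduced in~\S\ref{S.proofs}.

\section{Equations of low degree}\label{S.small}

\subsection{Notation}
In \S\S\ref{S.small}--\ref{S.deformations}, the degree~$d$ is sufficiently large
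and all implied constants are absolute. We write $a\lesssim b$ for
$a\le b+O(d^{5/3})$. Degrees of sheaves on~$X$ refer to the hyperplane
class~$H$; thus, $\deg\CO(1)=d$. Let
\[
T:=T_{\PP^3}|_X,\qquad Q:=T(-1)=\CO^4/\CO(-1).
\]
We use freely that $X$ has fewer than $11d^2$ lines, that $M^2=2-d$ for each
line~$M$, and that $X$ has two distinct asymptotic directions at a general point.

Choose a plane at infinity $\{x_0=0\}$ not tangent to~$X$; it contains no line
of~$X$. Let $x\in\C^3$ be the affine coordinates, $f(x)=0$ the equation of~$X$,
and $v_M\in\C^3$ a direction vector of a line~$M$. Over the affine part, the
coordinates trivialize $T$, $Q$, and the associated tensor bundles.

A polynomial in~$x$, possibly vector valued or involving other variables, is
called \emph{small} if its degree in~$x$ is $O(d^{2/3})$. The degrees in the
other variables will always be bounded. Hence, products, factors, derivatives,
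and resultants of small polynomials are small. A line $M\subset X$
\emph{satisfies} a polynomial $q(x;v)$, homogeneous in $v\in\C^3$, if
$q(x;v_M)=0$ for all $x\in M$.

\subsection{Small polynomials}

\begin{lemma}\label{lem.Gauss}
Let $\Theta(x;y)\ne0$ be a small polynomial, homogeneous of degree $j\ge0$ in
$y\in\C^3$. Then $\Theta(x;\nabla f)$ does not vanish identically on~$X$. Hence,
it vanishes on $\lesssim jd^2$ lines.
\end{lemma}

\begin{proof}
By the choice of the plane at infinity, $F$ and $F_i:=\partial F/\partial x_i$,
$i=1,2,3$, have no common zero in~$\PP^3$. Therefore, $\C[x_0,\dots,x_3]$ is a
free module over the polynomial ring $\C[F,F_1,F_2,F_3]$, and it has a basis
containing all monomials of degree at most $d-2$. Homogenize~$\Theta$ in~$x$.
Then $\Theta(x;F_1,F_2,F_3)$ is a nontrivial combination of such monomials with
coefficients in $\C[F_1,F_2,F_3]$, so it is not divisible by~$F$. The last
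statement is B\'ezout's theorem.
\end{proof}

The next lemma uses the standard interpolation argument, cf.~\cite{Kollar}.

\begin{lemma}\label{lem.lift}
Let $\CE$ be one of the bundles $T$, $T\oplus\CO$, $\Sym^2Q$ or their duals, and
let $\CF\subset\CE$ be a saturated subsheaf of rank~$k$ with
$\deg\CF\ge-O(d^{4/3})$. Then, over the affine part of~$X$, there are $k$ small
sections of~$\CF$ that are linearly independent at a general point.
\end{lemma}

\begin{proof}
For an absolute constant~$n$, the bundle~$\CE$ is a subbundle of a sum of copies
of $\CO(n)$. The sheaf~$\CF$ is reflexive, hence locally free, and $\CF^\vee(n)$
is globally generated outside a finite set. So is $L:=\det(\CF^\vee(n))$. By
Bertini's theorem, a general divisor $Z\in|L|$ is reduced (or empty). Its degree
is $z=O(d^{4/3})$, and it imposes at most $(p+1)z$ conditions on forms of
degree~$p$. Hence, $Z$ lies in a surface of degree $p=O(d^{2/3})<d$, and
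$L^{-1}(p)$ has a nonzero section. It follows that
\[
\CF(p-n)=\textstyle\bigwedge^{k-1}(\CF^\vee(n))\otimes L^{-1}(p)
\]
is generated by global sections at a general point. The coordinates of these
sections are sections of $\CO(p+O(1))$, and they extend to~$\PP^3$.
\end{proof}

\subsection{Lines satisfying an equation}

\begin{lemma}\label{lem.count}
\leavevmode
\begin{enumerate}
\item If $e(x)\ne0$ is a small vector field, then $\lesssim d^2$ lines satisfy
the cross product $e\times v$.
\item If $q(x;v)\ne0$ is small and of degree $j\le2$ in~$v$, then
$\lesssim3jd^2$ lines satisfy~$q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement~(1) is Lemma~\ref{lem.Gauss} for $\Theta=e\cdot y$. In~(2), we can
assume that $q$ is irreducible and, by Lemma~\ref{lem.Gauss}, that $j>0$. A line
satisfying~$q$ also satisfies $q':=v\cdot\partial_xq$. Hence, it lies in the zero
locus of both resultants
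\[
R_1:=\Res_v\bigl(\nabla f\cdot v,\,q,\,q'\bigr),\qquad
R_2:=\Res_v\bigl(\nabla f\cdot v,\,q,\,D^2f(v,v)\bigr).
\]
Up to $O(d^{2/3})$, their degrees are at most $j(j+1)d\le3jd$ and $3jd$,
respectively. It suffices to show that they do not both vanish on~$X$.

Assume that they do. By Lemma~\ref{lem.Gauss}, $\Res_v(y\cdot v,q,q')=0$
identically; hence, $q$ divides~$q'$. Since $R_2|_X=0$, near a general point
of~$X$ one of the two families of asymptotic curves~$\gamma$ satisfies
$q(\gamma;\dot\gamma)=0$. A general curve in this family is not a line, so
$\dot\gamma$ and $\ddot\gamma$ span the tangent plane to~$X$. Euler's identity
and differentiation along~$\gamma$ give us
\[
\partial_vq(\gamma;\dot\gamma)\cdot\dot\gamma=0,\qquad
\partial_vq(\gamma;\dot\gamma)\cdot\ddot\gamma=-q'(\gamma;\dot\gamma)=0.
\]
If $j=1$, this means that $\partial_vq\times\nabla f=0$ on~$X$, contradicting
Lemma~\ref{lem.Gauss}. If $j=2$, the restriction of~$q$ to the tangent plane is
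degenerate, i.e., the adjugate quadratic form of~$q$ vanishes at $\nabla f$. By
Lemma~\ref{lem.Gauss}, the adjugate form is zero. Then $q$ has rank one and is
reducible.
\end{proof}

\section{The Bogomolov inequality}\label{S.Bogomolov}

\subsection{Parabolic bundles}
Let $Y$ be a smooth projective surface, $\sum D_i$ a simple normal crossing
divisor, and $\CE$ a vector bundle of rank~$n$. A \emph{weighted flag} along~$D_i$
is a formal sum $A_i=\sum a_UU$ of nested subbundles $U\subset\CE|_{D_i}$, with
real coefficients $a_U>0$, $\sum a_U<1$. The weight of a vector is the sum of
the~$a_U$ over all~$U$ containing it; thus, the flags define a parabolic structure
on~$\CE$. We allow a Higgs field $\theta\colon\CE\to\CE\otimes\Omega_Y$,
possibly zero, such that $\theta\wedge\theta=0$ and $\theta(\partial)U\subset U$
for all members~$U$ of~$A_i$ and vectors~$\partial$ tangent to~$D_i$.

The \emph{parabolic degree} of a saturated subsheaf $\CF\subset\CE$ with respect
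to a class~$L$ is
\[
\pdeg\CF:=c_1(\CF)\cdot L+\sum_i(D_i\cdot L)\sum_Ua_U\rank(\CF|_{D_i}\cap U).
\]
The bundle is \emph{stable} if $\pdeg\CF/\rank\CF<\pdeg\CE/n$ for all
$\theta$-invariant saturated subsheaves $0\ne\CF\ne\CE$. For two subspaces of one
fiber of~$\CE$, let
\[
\langle U,U'\rangle:=\dim(U\cap U')-\tfrac1n\dim U\dim U',
\]
and extend this pairing to weighted flags by bilinearity.

\begin{theorem}[T.~Mochizuki {\cite[Theorem~6.5]{Mochizuki}}]\label{th.BG}
If $(\CE,\theta)$ is stable with respect to an ample class, then $\Delta\le0$,
where
\begin{multline}\label{eq.Delta}
\Delta:=2\ch_2(\CE)-\frac{c_1(\CE)^2}n
+2\sum_i\sum_Ua_U\Bigl(\deg U-\frac{\rank U}n\,c_1(\CE)\cdot D_i\Bigr)\\
+\sum_i\langle A_i,A_i\rangle D_i^2
+2\sum_{i<j}\sum_{x\in D_i\cap D_j}\langle A_i,A_j\rangle_x.
\end{multline}
\end{theorem}

Here, $\Delta$ is $2\ch_2-c_1^2/n$ for the parabolic Chern character, written out
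by Mochizuki's formula; see also \cite[Definition~6.4]{Panov}. (Our weights have
the opposite sign.)

\subsection{Configurations of lines}\label{s.config}
Let $\fL$ be a set of lines in~$X$ and $N:=|\fL|$. Denote by~$m_x$ the number of
lines of~$\fL$ through a point~$x$. The (truncated) \emph{valency} of $M\in\fL$
and the total valency are
\[
\val M:=\sum_{x\in M}\min\{m_x-1,2\},\qquad I=I(\fL):=\sum_{M\in\fL}\val M.
\]
A double point contributes~$2$ to~$I$, and a point of multiplicity $m\ge3$
contributes~$2m$. The average valency is $\bar v:=I/N$.

Let $Y\to X$ be the blow-up of the points with $m_x\ge3$. We apply
Theorem~\ref{th.BG} to bundles pulled back from~$X$, with flags along the strict
transforms of the lines and along the exceptional curves~$E_x$. It suffices to
check the stability with respect to~$H$. Indeed, the parabolic $H$-degrees of
subsheaves form a discrete set, whereas their parabolic degrees with respect to a
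fixed ample class~$L$ on~$Y$ are bounded above. Hence, an $H$-stable bundle is
$(H+\epsilon L)$-stable for small $\epsilon>0$. Since $E_x\cdot H=0$, the check
can be done on~$X$, ignoring the flags along~$E_x$.

\subsection{The symmetric square}

\begin{proposition}\label{prop.square}
If $N\ge6.7d^2$, then $8N^2\le5d\bigl(5(d-2)N+I\bigr)$.
\end{proposition}

Let $\CE:=\Sym^2Q$, $\theta:=0$, and $\beta:=5d/N$. Along a line $M\in\fL$, we
take the flag $\beta U_M$, where $U_M\cong\CO_M(2)$ is the line subbundle spanned
by~$v_M^2$. Along~$E_x$, we take the constant subspace $\Sym^2T_xX$, with the
same coefficient~$\beta$.

\begin{lemma}\label{lem.stable}
If $N\ge6.7d^2$, this parabolic bundle is stable.
\end{lemma}

\begin{proof}
A line bundle on~$X$ that is globally generated outside a finite set is either
trivial or of degree at least $d-1$, the gonality of a smooth plane section. Apply
this to the determinant of a torsion free quotient of~$Q$ of rank $1$ or~$2$.
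Since neither $Q^\vee$ nor $\bigwedge^2Q^\vee$ has sections, the degree is at
least $d-1>2d/3$. Thus, $Q$ is stable, and $\CE$ is semistable as an ordinary
bundle, see \cite[\S3.2]{HL}. Its rank is~$6$ and its degree is~$4d$.

Let $\CF\subset\CE$ be saturated, of rank $1\le k\le5$, and let $N_\CF$ be the
number of lines $M\in\fL$ such that $U_M\subset\CF$ at a general point of~$M$. We
need to show that
\begin{equation}\label{eq.stable}
\deg\CF+5dN_\CF/N<3kd/2.
\end{equation}
We can assume that $\deg\CF\ge-5d$. Then Lemma~\ref{lem.lift} applies both
to~$\CF$ and to its annihilator $\CF^\perp\subset\CE^\vee$. We claim that
\begin{equation}\label{eq.NF}
N_\CF\lesssim kd^2\quad\text{if $k\le4$},\qquad
N_\CF\lesssim6d^2\quad\text{if $k=5$}.
\end{equation}
This implies~\eqref{eq.stable}. For $k\le4$, we have $\deg\CF\le2kd/3$ and
$N_\CF/N<k/6$. For $k=5$, the quotient $\CE/\CF$ has positive degree, hence
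degree at least $d-1$. Thus, $\deg\CF\le3d+1$, and it remains to observe that
$3+30/6.7<15/2$.

We prove~\eqref{eq.NF} case by case. Sections of~$\CF^\perp$ are quadratic forms
in~$v$ satisfied by all lines counted by~$N_\CF$. Hence, the case $k=5$ is
Lemma~\ref{lem.count}(2).

If $k=4$, we have two independent small quadratic forms $q_1$, $q_2$. If they
are coprime over $\C(x)$, we apply Lemma~\ref{lem.Gauss} to
$\Res_v(y\cdot v,q_1,q_2)$, which has degree~$4$ in~$y$. Otherwise,
$q_i=\omega l_i$ for small linear forms $\omega$, $l_1$, $l_2$, the last two
independent. By Lemma~\ref{lem.count}, $\lesssim3d^2$ lines satisfy~$\omega$ and
$\lesssim d^2$ lines satisfy both $l_1$ and~$l_2$ (take $e=l_1\times l_2$).

If $k\le3$, let $s_1,\dots,s_k$ be independent small sections of~$\CF$, regarded
as symmetric matrices. The matrix~$v_M^2$ annihilates $\nabla f$ along~$M$.
Hence, the vectors $s_i\nabla f$ are linearly dependent along each line counted
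by~$N_\CF$. If a $(k\times k)$-minor of $[s_1y,\dots,s_ky]$ is a nonzero
polynomial, we are done by Lemma~\ref{lem.Gauss}.

Otherwise, at a general point $x\in X$, each vector~$y$ is annihilated by a nonzero
matrix in the fiber~$\CF_x$. Then $\PP(\CF_x)$ has infinitely many points of rank
one. Indeed, if not, a general vector~$y$ spans the kernel of a matrix
$s\in\CF_x$ of rank two. By a dimension count, $k=3$ and the determinant vanishes
on~$\CF_x$. Differentiating it at~$s$, we get $y\cdot s'y=0$ for all
$s'\in\CF_x$, which is absurd as $y$ is general. Now, the squares of the points of
a plane curve span a space of dimension at most~$3$ only if the curve is a line.
Thus, $k=3$ and $\CF_x$ is the symmetric square of a plane. The cross product of
two suitable columns of the matrices~$s_i$ is a small linear form $\omega\ne0$
defining this plane. All lines counted by~$N_\CF$ satisfy~$\omega$, and
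Lemma~\ref{lem.count}(2) gives $N_\CF\lesssim3d^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.square}]
We evaluate~\eqref{eq.Delta}. Since $\ch\CE=10-4e^{-H}$, the first two terms add
up to $-4d-\frac{16}6d=-\frac{20}3d$. Each line contributes
\[
2\beta\bigl(2-\tfrac46\bigr)-\tfrac56(d-2)\beta^2,
\]
and each double point contributes $-\frac26\beta^2$. At a point of multiplicity
$m\ge3$, the squares of $m$ lines drop by~$1$, and we gain a $(-1)$-curve and $m$
crossings. Their total contribution is
\[
\bigl(-\tfrac56m-\tfrac32+m\bigr)\beta^2\ge-\tfrac{2m}6\beta^2.
\]
Hence, by Lemma~\ref{lem.stable} and Theorem~\ref{th.BG},
\[
0\ge-\tfrac{20}3d+\tfrac83\beta N-\tfrac16\beta^2\bigl(5(d-2)N+I\bigr).
\]
For $\beta=5d/N$, this is the inequality stated.
\end{proof}

\section{Deformations}\label{S.deformations}

This section is devoted to the following statement.

\begin{proposition}\label{prop.moving}
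Assume that $N\ge6.7d^2$ and that all lines of~$\fL$ survive a nontrivial first
order deformation. Then there is a subset $\fL'\subset\fL$ such that
\[
|\fL\smallsetminus\fL'|=O(d^{5/3}),\qquad
I(\fL')\le\bigl(6d+O(d^{2/3})\bigr)|\fL'|.
\]
\end{proposition}

\subsection{The Higgs bundle}
Let $F+\varepsilon G$ be the deformation and $g$ the affine form of~$G$. Consider
the rank~$3$ subbundle
\[
V:=\ker\bigl[T\oplus\CO\to\CO(d),\ (u,s)\mapsto dF(u)+sG\bigr].
\]
The velocity of a line $M\in\fL$ is a section of its normal bundle in~$\PP^3$. In
the affine coordinates, it is an affine map $w_M\colon M\to\C^3$, defined
modulo~$v_M$, and
\begin{equation}\label{eq.wM}
g+w_M\cdot\nabla f=0\quad\text{on $M$}.
\end{equation}
The tangent bundle of~$M$ and $(w_M,1)$ span a subbundle $V_M\subset V|_M$ of
rank~$2$ and degree~$2$. If two lines $M\ne M'$ meet at~$x$, then $V_M$
and~$V_{M'}$ are distinct planes in the $3$-space~$V_x$, so they intersect in a
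line.

Let $\CE:=\CO'\oplus T\oplus\CO$, where $\CO'$ is another copy of~$\CO$. The Higgs
field~$\theta$ is zero on $T\oplus\CO$ and maps $\CO'$ to $T\otimes\Omega_X$ by
the inclusion $T_X\subset T$. Let $\alpha:=d^{-2/3}$ and take the flags
\[
\alpha\,(\CO'\oplus V_M)\quad\text{along $M$},\qquad
\alpha\,\CO'+2\alpha\,(\CO'\oplus V_x)\quad\text{along $E_x$}.
\]
They are compatible with~$\theta$, since $\theta(v_M)$ takes values in~$V_M$ and
the pull-back of~$\theta$ vanishes on the vectors tangent to~$E_x$.

\begin{lemma}\label{lem.Higgs}
If $(\CE,\theta)$ is stable, then $I\le(6d+4d^{2/3})N$.
\end{lemma}

\begin{proof}
Since $\ch\CE=4e^H+1$, the first two terms of~\eqref{eq.Delta} add up to
$\frac45d$. Each line contributes
$2\alpha\bigl(2-\frac{12}5\bigr)-\frac65(d-2)\alpha^2$, and each double point
contributes $2\bigl(2-\frac95\bigr)\alpha^2=\frac25\alpha^2$. A point of
multiplicity $m\ge3$ contributes
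\[
\bigl(-\tfrac65m-\tfrac{24}5+\tfrac{16}5m\bigr)\alpha^2\ge\tfrac{2m}5\alpha^2.
\]
By Theorem~\ref{th.BG}, we have
$0\ge4d-4\alpha N+\alpha^2\bigl(I-6(d-2)N\bigr)$.
\end{proof}

\begin{lemma}\label{lem.field}
If $(\CE,\theta)$ is not stable, there are a small polynomial $P\ne0$ and a small
vector field~$\xi$ such that
\begin{enumerate}
\item $Pg+\xi\cdot\nabla f=0$ on~$X$, and
\item $\xi\equiv Pw_M\bmod v_M$ along each line $M\in\fL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\CF$ be a subsheaf of rank $k\le4$ violating the stability, and let $\rho$ be
the average over $M\in\fL$ of the generic rank of $\CF|_M\cap(\CO'\oplus V_M)$.
Thus,
\[
\deg\CF+\alpha N\rho\ge\tfrac k5(4d+3\alpha N).
\]
All subsheaves of~$\CE$ have degree at most $O(d)$, whereas $\alpha N$ is of
order~$d^{4/3}$. Hence,
\begin{equation}\label{eq.rho}
\deg\CF\ge-O(d^{4/3}),\qquad\rho\ge\tfrac35k-O(d^{-1/3}).
\end{equation}
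The same lower bound on the degree holds for the saturated subsheaf
$\CF_0:=\CF\cap T$ of~$T$ and for the quotient
$\CF/\CF_0\subset\CO'\oplus\CO$. Let $k_0:=\rank\CF_0$.

If $\CF$ has a nonzero projection to~$\CO'$, then $\CF_0\supset T_X$ by the
$\theta$-invariance. Since $\deg T_X=-d(d-4)$, we must have $\CF_0=T$. Then
$k=4$ and $\rho=2$, contradicting~\eqref{eq.rho}.

Thus, $\CF\subset T\oplus\CO$. Let $\rho_0$ be the proportion of the lines tangent
to~$\CF_0$. By Lemmas~\ref{lem.lift} and~\ref{lem.count}, applied to~$\CF_0$ or
its annihilator, we have
\[
\rho_0\le0,\ \tfrac16,\ \tfrac12,\ 1\qquad\text{for}\quad k_0=0,\ 1,\ 2,\ 3,
\quad\text{respectively}.
\]
If $k=k_0$, then $\rho=\rho_0$. If $k=k_0+1$, the projection $\CF\to\CO$ vanishes
along $O(d^{4/3})$ lines, and $\rho\le1+\rho_0+o(1)$. Comparing this
to~\eqref{eq.rho}, we see that the only possibility is $k_0=0$, $k=1$, and
$\rho>\frac12$.

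Let $(\xi,P)$ be a small section of~$\CF$ given by Lemma~\ref{lem.lift}; we have
$P\ne0$ because $k_0=0$. The polynomial $Pg+\xi\cdot\nabla f$ has degree at most
$d+O(d^{2/3})$ and vanishes on more than $N/2>3d^2$ lines. This proves~(1).

Now, let $M\in\fL$ be any line, say $M=\{x_2=x_3=0\}$, and $\eta:=\xi-Pw_M$.
By~(1) and~\eqref{eq.wM}, we have $\eta_2f_2+\eta_3f_3=0$ on~$M$, where
$f_i:=\partial f/\partial x_i$. Since $X$ is smooth,
\begin{equation}\label{eq.degree}
(f_2:f_3)\colon M\to\PP^1\quad\text{has degree $d-1$}.
\end{equation}
As $\eta$ is small, we conclude that $\eta_2=\eta_3=0$.
\end{proof}

\subsection{The vector field}\label{s.field}
In view of Lemma~\ref{lem.Higgs}, it remains to prove
Proposition~\ref{prop.moving} in the presence of a rational vector field
$w:=\xi/P$ as in Lemma~\ref{lem.field}. Along each line $M\in\fL$ not contained in
$\{P=0\}$, this field is affine modulo~$v_M$. Hence, all but $O(d^{5/3})$ lines
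of~$\fL$ satisfy the small vector valued cubic form
\[
\Psi(x;v):=P^3D^2w(v,v)\times v.
\]

First, $\Psi\ne0$. Otherwise, $D^2w(a,b)=\lambda(a)b+\lambda(b)a$ for a rational
$1$-form~$\lambda$. The symmetry of $D^3w(a,b,c)$, evaluated at three independent
vectors, shows that $\lambda$ is constant. Then $w=w_0+Ax+\lambda(x)x$ is a vector
field on~$\PP^3$, and the deformation is trivial by Lemma~\ref{lem.field}(1).

Let $q$ be the greatest common divisor of the components of~$\Psi$, and let $j$ be
its degree in~$v$. Since $\Psi\cdot v=0$, we have $j\le2$ and
\[
\Psi=q\,(e\times v),
\]
where $e(x;v)$ is small, of degree $2-j$ in~$v$. For a general point~$x$, the
equation $e\times v=0$ has finitely many solutions $v\in\PP^2$. We show that
$j>0$ implies $N\lesssim6d^2$, which contradicts the hypothesis, and then we bound
the valency in the case $j=0$.

\subsubsection{The case $j=1$}
Here, $e=Av$ for a small matrix $A(x)$, and $A(x)$ has finitely many eigenlines
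for general~$x$. Hence, its transpose~$A^t$ has a cyclic vector, i.e.,
\[
\Theta:=\det\bigl[y,\,A^ty,\,(A^t)^2y\bigr]\ne0.
\]
If $v_M$ is an eigenvector of~$A$ along~$M$, then, for $y=\nabla f$, all three
columns annihilate~$v_M$. By Lemma~\ref{lem.Gauss}, there are $\lesssim3d^2$ such
lines. By Lemma~\ref{lem.count}(2), another $\lesssim3d^2$ lines satisfy~$q$.

\subsubsection{The case $j=2$}
Here, $e=e(x)$ is a vector field, $q$ is a quadratic form, and
\[
D^2w(a,b)=P^{-3}q(a,b)e+\lambda(a)b+\lambda(b)a.
\]
Fix a general point~$x$ and a plane $\Pi=\ker y$ containing~$e(x)$. For
$a,b,c\in\Pi$, the symmetry of $y\cdot D^3w(a,b,c)$ reads
\begin{equation}\label{eq.symmetry}
q(a,b)\,(y\cdot D_ce)=q(a,c)\,(y\cdot D_be).
\end{equation}

Assume that $q|_\Pi$ is degenerate for all such planes. Then either $q(e,e)=0$ or
$q$ has rank one. In the former case, a line satisfying $e\times v$ either
satisfies~$q$ or lies in $\{e=0\}$, and $N\lesssim6d^2$ by
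Lemma~\ref{lem.count}. In the latter case, the same lemma gives
$N\lesssim3d^2+d^2$.

Otherwise, $q|_\Pi$ is nondegenerate for a general plane~$\Pi$,
and~\eqref{eq.symmetry} implies that $y\cdot D_be=0$ for $b\in\Pi$. Thus, $D_be$
and~$b$ are proportional modulo~$e$ for all~$b$. By linearity,
$D_be\equiv\kappa b\bmod e$ for a function $\kappa(x)$. This property persists if
we reorder the coordinates and rescale~$e$ to $(e_1,e_2,1)$, and then it reads
\[
de_i=\kappa\,(dx_i-e_i\,dx_3),\qquad i=1,2.
\]
Differentiating, we get $d\kappa=-\kappa^2dx_3$. Hence, either $\kappa=0$ and the
$e_i$ are constant, or $e_i=(x_i-c_i)/(x_3-c_3)$ for some $c\in\C^3$. In both
cases, $e$ is directed along the lines through a fixed point of~$\PP^3$. At
most~$d$ lines of~$X$ pass through a point. Therefore, all but $O(d^{5/3})$ lines
of~$\fL$ satisfy~$q$, and $N\lesssim6d^2$ again.

\subsubsection{The case $j=0$}
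Choose two constant linear combinations $\psi_1$, $\psi_2$ of the components
of~$\Psi$ that are coprime over $\C(x)$. For a general constant vector~$y$, the
small polynomial
\[
\delta(x):=\Res_v(y\cdot v,\psi_1,\psi_2)
\]
is nonzero. Wherever $\delta(x)\ne0$, the cubics $\psi_1$, $\psi_2$ have finitely
many common zeros in~$\PP^2$. Let $\fL'$ consist of the lines of~$\fL$ not
contained in $\{P\delta=0\}$. We have removed $O(d^{5/3})$ lines.

Fix $M\in\fL'$, say $M=\{x_2=x_3=0\}$, and let $M^\circ$ be the set of its affine
points where $\delta\ne0$. The other points of~$M$ contribute $O(d^{2/3})$ to the
valency. Consider
\[
Z:=\bigl\{(x,u)\in M^\circ\times\PP^2\bigm|\Psi(x;u)=0\bigr\}.
\]
This is the zero locus of a family of sections of the rank~$2$ bundle
$T_{\PP^2}(1)$, each with finitely many zeros. Since $c_2(T_{\PP^2}(1))=7$, the
set~$Z$ has pure dimension one and degree at most~$7$ over~$M^\circ$. One of its
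components is $M^\circ\times\{v_M\}$. Let $Z'\subset M\times\PP^2$ be the closure
of the union of the others. Its degree over~$M$ is at most~$6$. Its degree with
respect to $\CO_{\PP^2}(1)$ is $O(d^{2/3})$, by B\'ezout's theorem applied to
$\psi_1$ and~$\psi_2$.

Distinct lines $M'\in\fL'\smallsetminus\{M\}$ meeting~$M^\circ$ give us distinct
points $(x,v_{M'})\in Z'$. These points lie in the divisor
\[
f_2(x)u_2+f_3(x)u_3=0
\]
of bidegree $(d-1,1)$. No component of~$Z'$ lies in this divisor: by
\eqref{eq.degree}, the map $(u_2:u_3)$ would have degree at least $d-1$ on such a
component. Hence, there are at most $6(d-1)+O(d^{2/3})$ such lines, and the
valency of~$M$ in~$\fL'$ is at most $6d+O(d^{2/3})$. This completes the proof of
Proposition~\ref{prop.moving}.\qed

\section{The valency of a line}\label{S.valency}

In this section, $d\ge3$ is arbitrary. Let $M\subset X$ be a line. Near a point
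of~$M$, choose affine coordinates $(s,t,z)$ so that $M=\{t=z=0\}$ and $X$ is given
by
\[
z=\sum_{i\ge1}\phi_i(s)t^i,\qquad\phi_1(0)=0.
\]
The function~$\phi_1$ is the map~\eqref{eq.degree}. Hence, its ramification
indices $e:=\ord\phi_1$ satisfy $\sum(e-1)=2d-4$. The second asymptotic line at a
general point $s\in M$ is $t\mapsto(s+at,t,\phi_1(s)t)$, where
$a(s):=-\phi_2/\phi_1'$. Since $X$ is not ruled, we have
\begin{equation}\label{eq.contact}
\sum_{i\ge1}\phi_i(s+at)t^i-\phi_1(s)t=\sigma(s)t^k+O(t^{k+1}),\qquad\sigma\ne0,
\end{equation}
for some $k=k(M)\ge3$. The coefficient~$\sigma$ is a rational section of
$\CO_M(d)\otimes\CN_{M/X}^{-k}$, a line bundle of degree $d+k(d-2)$.

The lines with $k=3$ are Segre's lines of the first kind, and for them the next
lemma gives his bound $8d-14$, see~\cite{Segre}.

\begin{lemma}\label{lem.valency}
One has $\val M\le(k+5)(d-2)+2$.
\end{lemma}

\begin{proof}
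At a point with $e=1$, the section~$\sigma$ is regular. At most one other line
passes through this point, and $\sigma$ vanishes if there is one. At a point with
$e\ge2$, let $\pi\ge0$ be the order of the pole of~$\sigma$, and let $\mu\le2$ be
the contribution of the point to $\val M$. It suffices to show that
\begin{equation}\label{eq.pole}
\pi+\mu\le2(e-1),
\end{equation}
as then $\val M\le d+k(d-2)+2(2d-4)$.

If $a$ is regular, then $\pi=0$ and~\eqref{eq.pole} holds. Assume that $a$ has a
pole of order $j\ge1$, let $\nu:=e+j+1$, and substitute $t=su/a$
in~\eqref{eq.contact}. The $i$-th term of the sum becomes
$\phi_i(s(1+u))(s/a)^iu^i$, and its order in~$s$ is
$\nu_i:=\ord\phi_i+i(j+1)$. We have $\nu_1=\nu$. The vanishing of the coefficients
of $u^2,\dots,u^{k-1}$ shows, by induction, that $\nu_i\ge\nu$ for all $i<k$.
Comparing the coefficients of~$u^k$, we obtain
\[
\pi\le\max\{0,\,k(j+1)-\nu\}.
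\]

The terms of order~$\nu$ in~$s$ give us a congruence
\[
\sum_{i=1}^{k-1}c_iu^i(1+u)^{\nu-i(j+1)}\equiv c_1u\bmod u^k,
\]
where $c_1\ne0$, and $c_i=0$ whenever $i(j+1)>\nu$. Divide it by $c_1u(1+u)^e$ and
let $l:=k-2$. Then $c_{l+1}/c_1$ is the coefficient of~$U^l$ in the expansion of
$(1+u)^{-e}$ in the powers of $U:=u(1+u)^{-j-1}$. By the Lagrange inversion
formula,
\[
\frac{c_{l+1}}{c_1}=-\frac el\binom{l(j+1)-e-1}{l-1}.
\]
If $lj\ge e$, the left hand side vanishes and the right hand side does not. Thus,
$lj\le e-1$ and $l+j\le lj+1\le e$. Since $k(j+1)-\nu=lj+l+j+1-e$, we conclude
that $\pi\le e$.

This proves~\eqref{eq.pole} for $e\ge4$. If $e\le3$, observe that
$\ord\phi_2=e-1-j$. If $\phi_2(0)\ne0$, the tangent cone of the section
$X\cap\{z=0\}$ is $t^2=0$, and $\mu=0$. Otherwise, $e=3$ and $j=1$; the cone is
$t^2(cs+c't)=0$ with $c\ne0$, and $\mu\le1$. In both cases, \eqref{eq.pole} holds.
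\end{proof}

The following lemma extends the fact that a line of the second kind is a multiple
component of the flecnodal divisor, see~\cite{BR,Segre}.

\begin{lemma}\label{lem.flecnodal}
One has $\sum_M(k(M)-2)\le d(11d-24)$, the sum running over all lines in~$X$.
\end{lemma}

\begin{proof}
The flecnodal divisor is the zero divisor of the resultant of the quadratic and
cubic terms of the expansion of~$X$ as a graph over its tangent plane. This
resultant is a nonzero section of $\CO(11d-24)$, see \cite[\S11.2]{EH}. Near a
general point of~$M$ it is, up to a unit, the product of the values of the cubic
term at the two asymptotic directions. The first factor vanishes along~$M$. The
second asymptotic lines along~$M$ sweep out a ruled surface, for which the second
factor is identically zero. By~\eqref{eq.contact}, the graph of this surface
agrees with~$X$ modulo~$t^k$, so their $3$-jets agree modulo~$t^{k-3}$. Hence, the
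second factor for~$X$ is divisible by~$t^{k-3}$, and $M$ has multiplicity at least
$k-2$.
\end{proof}

\section{Proofs and remarks}\label{S.proofs}

\subsection{Proof of Theorem~\ref{th.main}}\label{proof.main}
In view of Clebsch's bound, by increasing~$C$ we can assume that $d$ is large. Let
$\fL$ be a set of $N\ge\frac{55}8d^2$ lines surviving a nontrivial deformation.
Take the subset~$\fL'$ given by Proposition~\ref{prop.moving}. Its size
$N'=N-O(d^{5/3})$ is at least $6.7d^2$, and Proposition~\ref{prop.square} yields
\[
8N'\le5d\bigl(5d+6d+O(d^{2/3})\bigr).
\]
Hence, $N\le\frac{55}8d^2+O(d^{5/3})$, which is the first statement.

Now, fix $d$ and an integer~$N$ above the threshold. Let $\mathcal S$ be the
scheme of tuples $(X;M_1,\dots,M_N)$, where $X$ is smooth of degree~$d$ and the
$M_i\subset X$ are distinct lines. It is quasi-projective over~$\mathbb Q$. Since
$H^0(\CN_{M_i/X})=0$, a tangent vector to~$\mathcal S$ is determined by the
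deformation of~$X$, and the latter is trivial. Thus, at each point, the tangent
space to~$\mathcal S$ equals that to the $\mathrm{PGL}(4,\C)$-orbit. It follows
that each orbit is open. Hence, there are finitely many orbits, and each of them
has a point over~$\overline{\mathbb Q}$.\qed

\subsection{Proof of Theorem~\ref{th.all}}\label{proof.all}
Let $\fL$ be the set of all lines in~$X$, and write $N=cd^2$; we can assume that
$c\ge6.7$. By Lemmas~\ref{lem.valency} and~\ref{lem.flecnodal},
\[
I\le\sum_M(k(M)+5)d\le7dN+11d^3.
\]
Then Proposition~\ref{prop.square} gives us $8c^2\le60c+55$, i.e.,
$c\le\frac14\bigl(15+\sqrt{335}\bigr)$.\qed

\subsection{Concluding remarks}

\begin{remark}
If the lines have double points only, the computation of
Proposition~\ref{prop.square} with $Q$ in place of $\Sym^2Q$ reproduces Miyaoka's
inequality $N\le d(2d-4+\bar v)$. The symmetric square does better as soon as
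$\bar v>3(d-2)$. The reason is that a crossing contributes $-2\beta^2/n$
to~\eqref{eq.Delta}, so crossings cost less when the rank~$n$ is larger. Miyaoka's
inequality would give the coefficient~$8$ instead of $\frac{55}8$ in
Theorem~\ref{th.main}.
\end{remark}

\begin{remark}
The order of growth of the threshold in Theorem~\ref{th.main} is optimal. For
general linear forms $l_i$, $l_i'$, the surface $l_1\cdots l_d=l_1'\cdots l_d'$ is
smooth and has at least $d^2$ lines, and these surfaces move in a family. The best
possible coefficient therefore lies between $1$ and~$\frac{55}8$. We do not know
whether any rigid surface of large degree exceeds the threshold.
\end{remark}

\end{document}
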